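\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}
\title[Partial regularity for the supercritical wave equation]{Partial Regularity and Scattering for the Defocusing Energy-Supercritical Wave Equation in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing wave equation $u_{tt}-\Delta u+|u|^{p-1}u=0$ on $\R^3$ for the energy-supercritical powers $5<p<7$, with arbitrary smooth compactly supported data. No symmetry and no a priori bound are assumed. We prove an $\epsilon$-regularity theorem in terms of the energy and draw three consequences. At every time, the singular set of a suitable weak solution has Hausdorff dimension at most $\frac{p-5}{p-1}$. After an explicit time the solution is bounded, and it scatters; in particular, every global classical solution scatters. If a classical solution blows up at time $T_+$, its critical Sobolev norm is at least a constant multiple of $|\log(T_+-t)|^{1/2}$. The results also cover systems for which blow-up is known to occur.
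\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns large solutions of
\[
\textrm{(NLW)}\qquad
\left\{\begin{array}{l}
u_{tt}-\Delta u+f(u)=0,\\
(u,u_t)|_{t=0}=(u_0,u_1)\in C_c^\infty(\R^3)\times C_c^\infty(\R^3).
\end{array}\right.
\]
Here $u$ takes values in $\R^m$ and $f=\nabla F$. The potential $F$ is homogeneous of degree $p+1$, and is smooth and positive away from the origin. The model case is $m=1$, $f(u)=|u|^{p-1}u$. We set
\[
a=\frac2{p-1},\qquad s_c=\frac32-a,\qquad \gamma=2s_c-2=\frac{p-5}{p-1}.
\]
The scaling $u\mapsto\lambda^au(\lambda t,\lambda x)$ preserves the equation and the $\dot H^{s_c}\times\dot H^{s_c-1}$ norm of the data. It multiplies the conserved \emph{energy}
\[
E=\int_{\R^3}\tfrac12|u_t|^2+\tfrac12|\nabla u|^2+F(u)\,dx
\]
by $\lambda^\gamma$. We always take $p>5$, so that $\gamma>0$ and the problem is \emph{energy-supercritical}.

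The data generate a unique \emph{classical solution} on a maximal interval $[0,T_+)$. To continue it further we truncate the potential. Fix a smooth function $\phi$ with
\[
\phi(s)=s\ \text{ for }0\le s\le1,\qquad \frac4{p+1}\le\frac{s\phi'(s)}{\phi(s)}\le1\ \text{ for }s>0,
\]
and with equality in the lower bound for $s\ge2$. For $k>0$ put $F_k=k\phi(F/k)$ and $f_k=\nabla F_k$. Let (NLW$_k$) be the equation with $f_k$ in place of $f$. Since $F_k$ has quartic growth, (NLW$_k$) has a global classical solution $u_k$ with data $(u_0,u_1)$.

By a \emph{suitable solution} of (NLW) we mean a limit in $L^2_{loc}$ of a sequence $u_{k_n}$ with $k_n\to\infty$. Suitable solutions exist, are global weak solutions, and coincide with the classical solution on $[0,T_+)$; see Section \ref{s:local}. The \emph{singular set} $\cS$ of such a solution is the closed set of points of $(0,\infty)\times\R^3$ having no neighborhood on which $u$ is essentially bounded. We write $\cS_t=\{x:(t,x)\in\cS\}$. Finally, $u_L$ denotes the free wave with data $(u_0,u_1)$, and
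\[
K=\sup_{t>0}\,t\|u_L(t)\|_{L^\infty}<\infty .
\]

Our main result is the following.

\begin{theorem}\label{t:main}
Let $5<p<7$. There is a constant $C$, independent of the data, such that every suitable solution $u$ of (NLW) has the following properties.
\begin{enumerate}
\item[(i)] For every $t>0$, the $\gamma$-dimensional Hausdorff measure of $\cS_t$ satisfies
\[
\mathcal H^\gamma(\cS_t)\le CE .
\]
\item[(ii)] Let $T_*=C\big(E^{1/\gamma}+K^{1/(1-a)}\big)$. Then $\cS\subset\{t\le T_*\}$ and
\begin{equation}\label{decay}
\sup_{t\ge T_*}\,t^{\frac{p-2}{p+1}}\|u(t)\|_{L^\infty}<\infty .
\end{equation}
Moreover, there is a free wave $u^+$ of finite energy such that
\begin{equation}\label{scatter}
\lim_{t\to\infty}\|(u-u^+,u_t-u^+_t)(t)\|_{\dot H^s\times\dot H^{s-1}}=0,\qquad1\le s\le2 .
\end{equation}
\end{enumerate}
\end{theorem}

For classical solutions we obtain a dichotomy.

\begin{theorem}\label{t:classical}
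Let $5<p<7$. The classical solution of (NLW) satisfies one of the following.
\begin{itemize}
\item $T_+=\infty$, the solution is bounded in $\dot H^{s_c}\times\dot H^{s_c-1}$ on $[0,\infty)$, and it scatters in that space.
\item $T_+\le T_*$, the set of blow-up points at time $T_+$ has finite $\mathcal H^\gamma$ measure, and
\begin{equation}\label{rate}
\liminf_{t\to T_+}\frac{\|(u(t),u_t(t))\|_{\dot H^{s_c}\times\dot H^{s_c-1}}}{|\log(T_+-t)|^{1/2}}\ge c,
\end{equation}
where $c>0$ does not depend on the data.
\end{itemize}
\end{theorem}

For larger powers the method gives only a conditional statement. When $p=7$ it allows arbitrary polynomial growth.

\begin{theorem}\label{t:large}
Let $p\ge7$, and let $N\ge0$ satisfy $(p-7)N<1$. If the classical solution is global and $\|u(t)\|_{L^\infty}\lesssim(1+t)^N$, then it is bounded in $\dot H^{s_c}\times\dot H^{s_c-1}$ on $[0,\infty)$ and scatters in that space.
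\end{theorem}

The large data theory in the supercritical regime has mostly been conditional. Kenig and Merle \cite{KM} proved that radial solutions in three dimensions are global and scatter if they remain bounded in the critical space. Killip and Visan \cite{KV} removed the symmetry assumption for odd $p$, and Bulut \cite{Bulut} treated the non-radial cubic equation in dimensions $d\ge6$. For radial solutions, Duyckaerts and Roy \cite{DR} showed that the critical norm of a non-scattering solution tends to infinity. Colombo and Haffter \cite{CH} obtained global regularity for $p<5+\delta$, where $\delta$ depends on the size of the data. Global weak solutions go back to Segal \cite{Segal} and Strauss \cite{Strauss}, and concentration in sequences of solutions was studied by Zheng \cite{Zheng}.

The a priori bound in \cite{KM,KV,Bulut} cannot simply be dropped. Tao \cite{Tao} constructed, for every $p>5$, a potential on $\R^{40}$ of the type considered here for which (NLW) blows up. In dimensions $d\ge4$ and for various powers, blow-up for the pure power equation was proved by Shao, Wei and Zhang \cite{SWZ1,SWZ2}, Buckmaster and Chen \cite{BC}, and Cadiot, Ionescu and Palasek \cite{CIP}.

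It is therefore natural to ask what holds for \emph{all} solutions. For the Navier--Stokes equations, the classical answers are Leray's eventual regularity \cite{Leray} and the partial regularity theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}. Theorem \ref{t:main} gives counterparts of both for an equation with no smoothing effect. We know of no earlier bound on the dimension of the blow-up set, and no earlier scattering theorem for arbitrary global solutions, for a non-radial supercritical wave equation. Theorem \ref{t:classical} shows that in our range the a priori bound holds as soon as the classical solution survives past the time $T_*$.

By \cite{Tao}, the second alternative of Theorem \ref{t:classical} does occur for systems. Whether it occurs for the scalar equation is not decided here. The rate in \eqref{rate} is that of the self-similar profile $(T_+-t+|x|)^{-a}$, although we do not prove that it is attained. Our unconditional results do not reach $p=7$ or higher dimensions. The source of the restriction on $p$ is explained in Section \ref{s:overview}.

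\subsection*{Organization of the paper}
Section \ref{s:prelim} fixes notation. Section \ref{s:overview} states the $\epsilon$-regularity theorem and outlines its proof. Sections \ref{s:local} and \ref{s:speed} contain the local theory and the flux estimates. We prove an interaction Morawetz estimate in Section \ref{s:morawetz}, apply it in Section \ref{s:rest}, and obtain $\epsilon$-regularity in Section \ref{s:eps}. Sections \ref{s:singular}--\ref{s:blowup} derive the theorems above. Two elementary computations are deferred to the Appendix.

\section{Preliminaries}\label{s:prelim}

Implicit constants may depend on $F$ and $\phi$. Unless stated otherwise, they do not depend on $k$ or on the solution. For $z=(t,x)$ we write $|z|=|t|+|x|$. We put $\Box=\partial_t^2-\Delta$ and
\[
\theta=\frac p{p+1},\qquad b=\frac{p-2}{p+1}=a+\gamma\theta .
\]
Indices are raised with $g=\mathrm{diag}(-1,1,1,1)$. Repeated indices are summed, and Latin indices run from $1$ to $3$.

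For a $C^2$ solution $u$ of (NLW$_k$), define
\[
\cL=\tfrac12|u_t|^2-\tfrac12|\nabla u|^2-F_k(u),\qquad G^{\mu\nu}=\partial^\mu u\cdot\partial^\nu u,\qquad T=G+\cL g .
\]
Then $\partial_\mu T^{\mu\nu}=0$. The energy and momentum densities are
\[
e=T^{00}=\tfrac12|u_t|^2+\tfrac12|\nabla u|^2+F_k(u),\qquad P^i=T^{0i}=-u_t\cdot\partial_iu .
\]
We have $|P|\le e-F_k(u)$, and every component of $T$ and $G$ is $O(e)$.

For $z=(t,x)$, let $\nu_z$ be the measure on the backward light cone of $z$ given by
\[
\int h\,d\nu_z=\int_{\R^3}h(t-|y|,x+y)\frac{dy}{4\pi|y|}.
\]
This definition is Lorentz invariant. Kirchhoff's formula reads
\begin{equation}\label{kirch}
u_k(z)=u_L(z)-\int_{\{t'\ge0\}}f_k(u_k)\,d\nu_z\qquad(t\ge0).
\end{equation}

We also use the Strichartz estimate \cite{GV}: every free wave $\ell$ satisfies
\begin{equation}\label{strich}
\|\ell\|_{L^{q_1}_tL^q_x}\lesssim_q\|(\ell,\ell_t)(0)\|_{\dot H^1\times L^2},\qquad\frac1{q_1}+\frac3q=\frac12,\quad6\le q<\infty .
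\end{equation}

\section{Overview of the proof of Theorem \ref{t:main}}\label{s:overview}

\subsection{The $\epsilon$-regularity theorem}
A \emph{diamond} $D$ of radius $R$ is a set of the form $\{|t'|+|x'|\le R\}$ in some inertial coordinates $(t',x')$. It is determined by $R$, its center, and the future unit timelike vector $n=\partial_{t'}$. We call it \emph{upright} if $n=\partial_t$. The concentric diamond with the same $n$ and radius $\lambda R$ is denoted by $\lambda D$.

The energy of $D$ is measured in its own frame:
\[
E(D)=\int_{|x'|\le R}T^{0'0'}\big|_{t'=0}\,dx' .
\]
The \emph{incoming wave} of $D$ is what remains of $u$ once the nonlinear sources inside $D$ are removed:
\[
u^D(z)=u(z)+\int_Df_k(u)\,d\nu_z,\qquad z\in D .
\]

\begin{theorem}\label{t:eps}
Let $p>5$, and let $\kappa\ge0$ satisfy $\kappa>(p-7)/3$. There is $\epsilon_0>0$ with the following property. Let $u$ be a $C^2$ solution of (NLW$_k$) near a diamond $D$ with center $z_0$ and radius $R$. Let $M>0$ bound $|u|$ on the part of $D$ lying in the causal past of $z_0$. If
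\[
E(D)\le\epsilon_0R^\gamma(R^aM)^{-\kappa}\qquad\text{and}\qquad|u^D|\le R^{-a}\ \text{ on }\tfrac12D,
\]
then $|u(z_0)|\le2R^{-a}$.
\end{theorem}

For $p<7$ we take $\kappa=0$, and $M$ then disappears from the hypotheses. Nothing is assumed about $u^D$ in the outer half of $D$. The solution may be arbitrarily large and rough there, and the theorem says that such behavior cannot reach the center.

\subsection{Decay of the rest energy}
Theorem \ref{t:eps} is proved by induction on scales. One cannot expect the energy in small upright diamonds to decay, since a thin beam carries a fixed amount of energy along a light ray. We show instead that the energy decays in a suitably boosted frame.

\begin{proposition}\label{p:slab}
Let $p>5$ and $\gamma_1<1/3$. There are $\epsilon_2>0$ and $0<r\le\rho\le1/200$, with $r^a\le1/2$, such that the following holds. Let $u$ be a $C^2$ solution of (NLW$_k$) near $D=\{|z|\le1\}$, and suppose that $E(D)\le\epsilon$ with $0<\epsilon\le\epsilon_2$.

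Then there is $t_0$ with $[t_0-\rho,t_0+\rho]\subset[-\frac18,0]$ such that every $z_1=(t_1,x_1)\in\frac14D$ with $|t_1-t_0|\le\rho$ is the center of a diamond $D'$ of radius $r$ satisfying
\[
E(D')\le r^{\gamma_1}\epsilon
\]
and
\begin{equation}\label{incl}
D'\subset\{|z-z_1|\le\rho\},\qquad\{z':|z'-z|\le r^2\}\subset D'\ \text{ for all }z\in\tfrac12D' .
\end{equation}
\end{proposition}

The exponent $1/3$ arises as follows. An interaction Morawetz estimate shows that, at a well chosen time, the invariant mass contained in any ball of radius $\rho$ is at most about $\rho^{1/2}\epsilon$. A boost with Lorentz factor at most about $\rho^{-1/2}$ brings the energy down to this size. The boosted diamond that fits in the ball has radius $r\sim\rho^{3/2}$, so its energy is about $r^{1/3}\epsilon$. This improves on the scaling rate $r^\gamma$ precisely when $p<7$.

Interaction Morawetz estimates originate in \cite{CKSTT}. For wave equations, functionals quadratic in the stress-energy tensor were used by Lindblad and Tao \cite{LT} and by Dodson \cite{Dodson}. Their positivity is related to Serre's work on divergence-free positive tensors \cite{Serre}. The difficulty is that $T$ is not positive semidefinite, because of the term $\cL g$. We average the functional over tilted time slices. This makes the kernel smooth in time as well as in space, so that the oscillating part of $\cL$ can be integrated by parts.

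\subsection{Conclusion of the argument}
The induction hypothesis applies to each diamond $D'$, so $u$ is bounded on a whole time slab. Everything that happened before this slab is far from the later points, and its influence is controlled by the energy flux in Kirchhoff's formula, as in J\"orgens \cite{Jorgens} and Grillakis \cite{Grillakis}. A continuity argument then carries the bound from the slab to the center of $D$.

\section{Review of the local theory}\label{s:local}

The following properties of the truncated potentials are checked in the Appendix.

\begin{lemma}\label{l:F}
Uniformly in $k$, for all $v,w\in\R^m$,
\begin{gather}
4F_k(v)\le v\cdot f_k(v),\qquad|v||f_k(v)|\lesssim F_k(v)\le F(v),\label{F1}\\
|f_k(v)|\lesssim F_k(v)^\theta\lesssim|v|^p,\label{F2}\\
F_k(v)\lesssim F_k(w)\quad\text{if }|v|\le2|w|,\label{F3}\\
|w||f_k(v)|\le F_k(v)+CF_k(w).\label{F4}
\end{gather}
\end{lemma}

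If $u$ solves (NLW$_k$), then $\lambda^au(\lambda z)$ solves (NLW$_{k'}$) with $k'=\lambda^{a(p+1)}k$. Hence the statement of Theorem \ref{t:eps} is invariant under scaling and under the Poincar\'e group.

The maps $f$ and $f_k$ are $C^5$. The standard energy method \cite{Sogge} gives unique local solutions in $H^4\times H^3$. They are $C^2$, propagate with unit speed, and persist as long as they stay bounded. For fixed $k$ we have $|Df_k(v)|\lesssim_k|v|^2$, and so
\[
\|\nabla f_k(u_k)\|_{L^2}\lesssim_k\|u_k\|_{L^6}^2\|\nabla u_k\|_{L^6}\lesssim E\|u_k\|_{\dot H^2}.
\]
By Gronwall's inequality, $u_k$ exists on all of $\R$; this is J\"orgens' theorem \cite{Jorgens}. Its energy is at most $E$.

By the Arzel\`a--Ascoli theorem, every sequence $u_{k_n}$ has a subsequence that converges in $C_{loc}(\R;L^2)$ and almost everywhere. By \eqref{F2}, $f_k(u_k)$ is bounded in $L^\infty_tL^{1/\theta}_x$. Thus, if $k_n\to\infty$, the limit is a weak solution of (NLW) with energy at most $E$. Finally, if $t<T_+$ and $k$ is large, uniqueness shows that $u_k$ equals the classical solution on $[0,t]$.

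\section{Finite speed of propagation}\label{s:speed}

In this section $u$ is a $C^2$ solution of (NLW$_k$) near an upright diamond $D$. After a translation, $D=\{|z|\le R\}$.

\begin{lemma}\label{l:flux}
\begin{enumerate}
\item[(i)] If $|\beta|\le\frac12$ and $s\in\R$, the integral of $e\,dx$ over $D\cap\{t-\beta\cdot x=s\}$ is at most $2E(D)$.
\item[(ii)] The integral of $F_k(u)\,dx$ over the part of any backward light cone that lies in $D$ is at most $E(D)$.
\item[(iii)] If $D'\subset D$ is a diamond with time direction $n=(n^0,\vec n)$, then
\[
E(D')\le\int_{|x|\le R}(n^0e-\vec n\cdot P)(0,x)\,dx .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a future unit timelike vector $n$, the current $J^\mu=-T^{\mu\nu}n_\nu$ is divergence free. It satisfies $J^0\ge|\vec J|$, as one sees in the frame of $n$.

Let $h$ be a $1$-Lipschitz function on $\R^3$. For $|x|\le R$, let $\tilde h(x)$ be the median of $h(x)$ and $\pm(R-|x|)$. Then $\tilde h$ is $1$-Lipschitz and vanishes for $|x|=R$. By the divergence theorem, the flux of $J$ through the graph of $\tilde h$ equals $\int_{|x|\le R}J^0(0,x)\,dx$. The flux density $J^0-\vec J\cdot\nabla\tilde h$ is nonnegative, and the graph of $\tilde h$ contains the part of the graph of $h$ lying in $D$. The flux through that part is therefore at most $\int_{|x|\le R}J^0(0,x)\,dx$.

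For (i) and (ii) take $n=\partial_t$ and use $|P|\le e-F_k(u)$. For (iii) take the hyperplane through the center of $D'$ orthogonal to $n$.
\end{proof}

By \eqref{F2}, H\"older's inequality and Lemma \ref{l:flux}(ii), we have for every $z$ and $\delta>0$
\begin{equation}\label{far}
\int_{D\cap\{|y|\ge\delta\}}|f_k(u)|\,d\nu_z\lesssim E(D)^\theta\Big(\int_{|y|\ge\delta}\frac{dy}{|y|^{p+1}}\Big)^{\frac1{p+1}}\lesssim E(D)^\theta\delta^{-b}.
\end{equation}
Here $y$ is the variable in the definition of $\nu_z$. If $|u|\le U$ on the part of the cone where $|y|\le\delta$, then also
\begin{equation}\label{near}
\int_{|y|\le\delta}|f_k(u)|\,d\nu_z\lesssim\delta^2U^p .
\end{equation}

\section{An interaction Morawetz estimate}\label{s:morawetz}

In this section and the next, $u$ is a $C^2$ solution of (NLW$_k$) near $D=\{|z|\le1\}$, and $E(D)\le\epsilon$ with $0<\epsilon\le1$. We fix $\sigma\in(0,1)$ and $0<\rho\le1/200$. Implicit constants may depend on $\sigma$, but not on $\rho$ or $\epsilon$.

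Let $\bar u$ be the mean of $u(0,\cdot)$ over the unit ball, and put $\tilde u=u-\bar u$. The equation gives
\begin{equation}\label{lag}
\cL=\tfrac14\Box|\tilde u|^2+H,\qquad H=\tfrac12\tilde u\cdot f_k(u)-F_k(u).
\end{equation}
The first term in \eqref{lag} will be controlled by the local averages
\[
A_s(t)=\sup_{x\in\R^3}\ s^{-3}\int_{|x'-x|\le s}\big(|\tilde u|^2\mathbf 1_{\frac34D}\big)(t,x')\,dx' .
\]

\begin{lemma}\label{l:hardy}
We have
\begin{equation}\label{H}
H\ge\tfrac12F_k(u)-C\epsilon,\qquad|H|\lesssim F_k(u)+\epsilon .
\end{equation}
There is $\eta=\eta(p)>0$ such that, if $\epsilon^\eta\le\rho^3$, then
\begin{equation}\label{A}
\int A_s(t)\,dt\lesssim s^{-\sigma/2}\epsilon\qquad\text{for }\rho\le s\le4 .
\end{equation}
\end{lemma}

\begin{proof}
By Poincar\'e's inequality, the $H^1$ norm of $\tilde u(0)$ on the unit ball is $O(\epsilon^{1/2})$. Hence $|\tilde u(0,x)|\le C_1\epsilon^{1/2}$ on a subset of the ball of measure at least $1$. If $|\bar u|\ge2C_1\epsilon^{1/2}$, then $|\bar u|\le2|u|$ on this set, and \eqref{F3} gives $F_k(\bar u)\lesssim\epsilon$. Otherwise $F_k(\bar u)\lesssim|\bar u|^{p+1}\lesssim\epsilon$. Now \eqref{H} follows from \eqref{F1} and \eqref{F4}.

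Extend $(\tilde u,u_t)(0)$ from the unit ball to a pair of size $O(\epsilon^{1/2})$ in $H^1\times L^2(\R^3)$. Let $\ell$ be the free wave with these data. On $D$ we have $\tilde u=\ell+w$, where
\[
w(t)=-\int_0^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}\big[\mathbf 1_Df_k(u)\big](t')\,dt' .
\]
Write $D_t=\{|x|\le1-|t|\}$ and let $|t|\le\frac34$. Spherical means are contractions on $L^{1/\theta}$. So \eqref{F2} and Lemma \ref{l:flux}(i) give $\|w(t)\|_{L^{1/\theta}(D_t)}\lesssim\epsilon^\theta$.

Integrating $u_t$ in time and using Lemma \ref{l:flux}(i) again, we find $\|\tilde u(t)\|_{H^1(D_t)}\lesssim\epsilon^{1/2}$. Therefore $\|w(t)\|_{L^6(D_t)}\lesssim\epsilon^{1/2}$. Since $1/\theta<2<6$ and $\theta>\frac12$, interpolation yields $\|w(t)\|_{L^2(D_t)}^2\lesssim\epsilon^{1+\eta}$ for some $\eta>0$. With $q=12/\sigma$, H\"older's inequality gives
\[
A_s(t)\lesssim s^{-\sigma/2}\|\ell(t)\|_{L^q}^2+s^{-3}\epsilon^{1+\eta}.
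\]
We integrate over $|t|\le\frac34$ and apply \eqref{strich}, in which $q_1>2$.
\end{proof}

From now on we assume $\epsilon^\eta\le\rho^3$. A prime on a function indicates evaluation at $z'=(t',x')$. Set
\[
|W(z,z')|^2=\sum_i|\partial_iu\otimes u_t'-u_t\otimes\partial_iu'|^2 .
\]

\begin{proposition}\label{p:morawetz}
Under these assumptions,
\[
\iint_{\substack{z,z'\in\frac12D\\|z-z'|\le10\rho}}\Big(|W(z,z')|^2+e(z)F_k(u(z'))\Big)\,dz\,dz'\lesssim\rho^{2-\sigma}\epsilon^2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the bilinear form.}
Let $\jb x=(\rho^2+|x|^2)^{1/2}$ and $\omega(x)=\jb x^{1+\sigma}$. Subscripts on $\omega$ denote derivatives. The matrix $(\omega_{ij})$ has the double eigenvalue
\[
\lambda(x)=(1+\sigma)\jb x^{\sigma-1},
\]
and its third eigenvalue lies in $[\sigma\lambda,\lambda]$.

For $\beta\in\R^3$, let $\tau$ be the linear form $\tau(z)=t-\beta\cdot x$. For a symmetric tensor $X$, write $X^{\tau\tau}=X^{\mu\nu}\tau_\mu\tau_\nu$ and $X^{\tau i}=X^{\mu i}\tau_\mu$. Put
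\[
Q_{\beta,x}(X,Y)=\omega_{ij}(x)\big(X^{ij}Y^{\tau\tau}+X^{\tau\tau}Y^{ij}-2X^{\tau i}Y^{\tau j}\big).
\]

Fix even nonnegative functions $\psi_0\in C_c^\infty(\R)$ and $\psi_1\in C_c^\infty(\R^3)$ with $\psi_0=1$ on $[-10,10]$ and $\int\psi_1=1$. We take $\psi_1$ supported in $|\beta|\le\beta_0$, where $\beta_0=\beta_0(\sigma)\le\frac12$ is chosen in Step 3. Define the symmetric bilinear form
\[
\cB(X,Y)=\iiint\frac1\rho\,\psi_0\Big(\frac{\tau(z-z')}\rho\Big)\psi_1(\beta)\,Q_{\beta,x-x'}\big(X(z),Y(z')\big)\,d\beta\,dz\,dz' .
\]
Let $0\le\chi\le1$ be smooth, equal to $1$ on $\frac12D$, and supported in $\frac34D$.

\emph{Step 2: the conservation laws.}
We claim that
\begin{equation}\label{BT}
|\cB(\chi T,\chi T)|\lesssim\epsilon^2 .
\end{equation}
Fix $\beta$ and put $X=\chi T$. In the coordinates $(\tau,x)$, which have unit Jacobian,
\[
\partial_\tau X^{\tau\tau}+\partial_iX^{\tau i}=O(e\mathbf 1_D),\qquad\partial_\tau X^{\tau j}+\partial_iX^{ij}=O(e\mathbf 1_D).
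\]
For $s\in\R$, consider
\[
I(\tau)=\iint\omega_j(x-x')\,X^{\tau j}(\tau,x)\,X^{\tau\tau}(\tau-s,x')\,dx\,dx' .
\]
We have $|\nabla\omega|\lesssim1$ on the region of integration. By Lemma \ref{l:flux}(i) and integration by parts,
\[
\frac{dI}{d\tau}=\iint\omega_{ij}(x-x')\big(X^{ij}X'^{\tau\tau}-X^{\tau j}X'^{\tau i}\big)\,dx\,dx'+O(\epsilon^2),
\]
where $X'=X(\tau-s,x')$. All terms vanish for $|\tau|>1$, so the integral in $\tau$ of the main term is $O(\epsilon^2)$. Integrate this against $\rho^{-1}\psi_0(s/\rho)\psi_1(\beta)\,ds\,d\beta$. By the symmetry $z\leftrightarrow z'$, the result is $\frac12\cB(X,X)$. This proves \eqref{BT}.

\emph{Step 3: the positive terms.}
Since $T-G=\cL g$, the identity \eqref{lag} gives
\begin{equation}\label{split}
\begin{split}
\cB(\chi T,\chi T)={}&\cB(\chi G,\chi G)+\cB\big(\chi(T+G),\chi Hg\big)\\
&+\tfrac14\cB\big(\chi(T+G),\chi(\Box|\tilde u|^2)g\big).
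\end{split}
\end{equation}
Write $\partial^\tau=\tau_\mu\partial^\mu$ and $W_\beta^i=\partial^iu\otimes\partial^\tau u'-\partial^\tau u\otimes\partial^iu'$. Then
\[
Q_{\beta,x}(G,G')=\omega_{ij}\,W^i_\beta\cdot W^j_\beta\ge\sigma\lambda|W_\beta|^2 .
\]
The quantity $W_\beta$ is affine in $\beta$, and $|W_0|=|W|$. As $\psi_1$ is even,
\begin{equation}\label{jensen}
\int\psi_1(\beta)|W_\beta|^2\,d\beta\ge|W|^2 .
\end{equation}

Next, using $|u_t|^2-\cL=e$ and $|\nabla u|^2\le2e$, we compute
\begin{align*}
Q_{0,x}(T+G,g)&=2e\,\Delta\omega-2\omega_{ij}\,\partial_iu\cdot\partial_ju\\
&\ge2(2+\sigma)\lambda e-4\lambda e=2\sigma\lambda e .
\end{align*}
Replacing $0$ by $\beta$ changes the left side by $O(|\beta|\lambda e)$. We may thus choose $\beta_0$ so that, for $|\beta|\le\beta_0$,
\[
\sigma\lambda e\le Q_{\beta,x}(T+G,g)\lesssim\lambda e .
\]

Insert the lower bound \eqref{H} into the second term of \eqref{split}. The constant $-C\epsilon$ contributes $O(\epsilon^2)$, because $\int\chi e\,dz\lesssim\epsilon$ and $\int_{|x|\le2}\lambda\,dx\lesssim1$. The remaining integrands are nonnegative, so we may restrict them to $z,z'\in\frac12D$ with $|z-z'|\le10\rho$. There $\chi=\chi'=\psi_0=1$ and $\lambda\sim\rho^{\sigma-1}$. In view of \eqref{jensen}, the sum of the first two terms on the right of \eqref{split} is at least
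\begin{equation}\label{lower}
c\,\rho^{\sigma-2}\iint_{\substack{z,z'\in\frac12D\\|z-z'|\le10\rho}}\big(|W|^2+eF_k(u')\big)\,dz\,dz'-C\epsilon^2 .
\end{equation}

\emph{Step 4: the oscillating term.}
Carrying out the integration in $\beta$, we have for scalar $h$
\[
\cB(X,hg)=\iint\mathcal K_{\mu\nu}(z-z')X^{\mu\nu}(z)h(z')\,dz\,dz' .
\]
We show in the Appendix that
\begin{equation}\label{kernel}
|\partial_{t,x}^{\,j}\mathcal K(t,x)|\lesssim\jb x^{\sigma-2-j}\,\mathbf 1_{\{|t|\le C\jb x\}},\qquad j=0,1,2 .
\end{equation}
Integrate by parts twice in $z'$, and split $\jb{x-x'}$ into dyadic ranges of size $s$, with $\rho\le s\le4$. The last term of \eqref{split} is then bounded by a constant times
\begin{align*}
\sum_ss^{\sigma-4}\iint_{|t-t'|\le Cs}\Big(\int\chi e(t,x)\,dx\Big)s^3A_s(t')\,dt\,dt'
&\lesssim\epsilon\sum_ss^\sigma\int A_s(t')\,dt'\\
&\lesssim\epsilon^2\sum_ss^{\sigma/2}\lesssim\epsilon^2,
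\end{align*}
where we used \eqref{A}. Combining this with \eqref{BT}, \eqref{split} and \eqref{lower} completes the proof.
\end{proof}

\section{Decay of the rest energy}\label{s:rest}

\begin{proof}[Proof of Proposition \ref{p:slab}]
Choose $\sigma\in(0,1)$ with $(1-\sigma)/3>\gamma_1$. The number $\rho$ will be fixed at the end, and then $\epsilon_2=\rho^{3/\eta}$.

\emph{Step 1: choice of the time.}
The interval $[-\frac18,0]$ contains $\gtrsim1/\rho$ disjoint intervals of length $20\rho$. By Proposition \ref{p:morawetz}, \eqref{A} and the pigeonhole principle, one of them, $J$, satisfies
\begin{gather}
\iint_{\substack{z,z'\in\frac12D,\ t\in J\\|z-z'|\le10\rho}}\big(|W|^2+eF_k(u')\big)\,dz\,dz'\lesssim\rho^{3-\sigma}\epsilon^2,\label{J1}\\
\int_JA_{5\rho}(t)\,dt\lesssim\rho^{1-\sigma}\epsilon .\label{J2}
\end{gather}
Let $t_0$ be the midpoint of $J$, and let $z_1$ be as in the statement.

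\emph{Step 2: the invariant mass.}
Let $0\le\zeta\le1$ be smooth, equal to $1$ for $|z-z_1|\le3\rho$, supported in $|z-z_1|\le5\rho$, and such that $|\partial^2\zeta|\lesssim\rho^{-2}$. Put
\[
\sE=\frac1\rho\int\zeta e\,dz,\quad\sP=\frac1\rho\int\zeta P\,dz,\quad\Lambda=\int\zeta\cL\,dz,\quad\Phi=\int\zeta F_k(u)\,dz .
\]
Then $|\sP|\le\sE\lesssim\epsilon$ and $|\Lambda|\le\rho\sE$. Since $e+\cL=|u_t|^2$ and $e-\cL=|\nabla u|^2+2F_k(u)$,
\[
\rho^2\sE^2-\Lambda^2=\int\zeta|u_t|^2\,\Big(\int\zeta|\nabla u|^2+2\Phi\Big).
\]
Expanding the square in the definition of $W$ gives
\[
\frac12\iint\zeta\zeta'|W|^2=\int\zeta|u_t|^2\int\zeta|\nabla u|^2-\rho^2|\sP|^2 .
\]
Hence
\begin{equation}\label{mass}
\rho^2(\sE^2-|\sP|^2)=\frac12\iint\zeta\zeta'|W|^2+2\Phi\int\zeta|u_t|^2+\Lambda^2 .
\end{equation}

By \eqref{J1}, both $\iint\zeta\zeta'|W|^2$ and $\rho\sE\Phi$ are $O(\rho^{3-\sigma}\epsilon^2)$. This bounds the first two terms on the right of \eqref{mass}. For the third, \eqref{lag}, \eqref{H} and \eqref{J2} give
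\[
|\Lambda|\lesssim\rho\int_JA_{5\rho}\,dt+\Phi+\rho^4\epsilon\lesssim\rho^{2-\sigma}\epsilon+\Phi .
\]
Therefore $\Lambda^2\le\rho\sE|\Lambda|\lesssim\rho^{3-\sigma}\epsilon^2$. We conclude that
\[
\sE^2-|\sP|^2\le\sm^2,\qquad\sm=C_2\,\rho^{(1-\sigma)/2}\epsilon,
\]
with a constant $C_2\ge1$ independent of $\rho$, $\epsilon$ and $z_1$.

\emph{Step 3: the boost.}
Let $\Gamma=\max(1,\sE/\sm)$. Then $\Gamma\le C_3\rho^{-1/2}$, with $C_3\ge1$ independent of $\rho$, $\epsilon$ and $z_1$. If $\Gamma=1$, take $n=\partial_t$. If $\Gamma>1$, then $\sP\ne0$, and we take
\[
n=\Big(\frac{\Gamma+\Gamma^{-1}}2,\ \frac{\Gamma-\Gamma^{-1}}2\,\frac{\sP}{|\sP|}\Big).
\]
In both cases
\begin{equation}\label{rest}
n^0\sE-\vec n\cdot\sP=\frac{\sE+|\sP|}{2\Gamma}+\frac\Gamma2(\sE-|\sP|)\le2\sm .
\end{equation}

Let $r=\rho^{3/2}/C_3$, so that $\Gamma r\le\rho$. Let $D'$ be the diamond with center $z_1$, radius $r$ and time direction $n$.

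A diamond of radius $s$ in one of the two frames lies in the concentric diamond of radius $\Gamma s$ in the other. Indeed, $n^0+|\vec n|=\Gamma$, so its two tips lie there, and diamonds are causally convex. This gives the first inclusion in \eqref{incl}. It also shows that $D'$ contains the upright diamond of radius $r/(2\Gamma)\ge r^2$ around any point of $\frac12D'$. That is the second inclusion.

For $|t-t_1|\le\rho$, the set $D'$ lies in the upright diamond with center $(t,x_1)$ and radius $2\rho$. Apply Lemma \ref{l:flux}(iii) to these diamonds and average over $t$. Since $n^0e-\vec n\cdot P\ge0$, the bound \eqref{rest} yields
\[
E(D')\le\frac1{2\rho}\int\zeta\,(n^0e-\vec n\cdot P)\,dz\le\sm\lesssim r^{(1-\sigma)/3}\epsilon .
\]
It remains to take $\rho$ so small that this is at most $r^{\gamma_1}\epsilon$ and $r^a\le\frac12$.
\end{proof}

\section{The $\epsilon$-regularity theorem}\label{s:eps}

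\begin{proof}[Proof of Theorem \ref{t:eps}]
The condition $\kappa>(p-7)/3$ means that $\gamma_1:=\gamma-a\kappa<\frac13$. Take $r,\rho,\epsilon_2$ from Proposition \ref{p:slab}, and set $U_0=2r^{-a}\ge4$. Let $C$ be a constant for which \eqref{far} and \eqref{near} hold. Choose first $0<\delta\le\rho$, and then $0<\epsilon_0\le\epsilon_2$, so that
\begin{equation}\label{choice}
C\delta^2(2U_0)^p\le\tfrac12,\qquad C\epsilon_0^\theta\delta^{-b}\le\tfrac12,\qquad C\epsilon_0^\theta(r^2/2)^{-b}\le1 .
\end{equation}

We prove by induction on $j\ge1$ that the theorem holds, for all $k$, $u$ and $D$, whenever $R^aM\le2^j$. For $j=1$ the conclusion is trivial. Assume the claim for $j$, and let $2<R^aM\le2^{j+1}$. By the symmetries we may suppose that $D=\{|z|\le1\}$. Then
\[
E(D)\le\epsilon:=\epsilon_0M^{-\kappa}\le\epsilon_0,\qquad|u^D|\le1\ \text{ on }\tfrac12D .
\]
Let $t_0$ be given by Proposition \ref{p:slab}, and put
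\[
\Omega=\{(t,x):t_0-\rho\le t\le0,\ |x|\le|t|\}\subset\tfrac14D .
\]

\emph{Step 1: the solution is bounded on a slab.}
Let $z_1\in\Omega$ with $t_1\le t_0$, and let $D'$ be the corresponding diamond. We check the hypotheses of the theorem for $D'$, with the same $M$.

First, $M$ bounds $|u|$ on the part of $D'$ in the past of $z_1$, because $D'\subset D$ and $z_1$ lies in the past of the origin. Next,
\[
E(D')\le r^{\gamma_1}\epsilon=\epsilon_0r^\gamma(r^aM)^{-\kappa}.
\]
Finally, let $z\in\frac12D'$. By \eqref{incl}, $z\in\frac12D$, and the points of the backward cone of $z$ outside $D'$ have $|y|\ge r^2/2$. So \eqref{far} and \eqref{choice} give
\[
|u^{D'}(z)|\le|u^D(z)|+\int_{D\setminus D'}|f_k(u)|\,d\nu_z\le2\le r^{-a}.
\]
Since $r^aM\le2^j$, the induction hypothesis applies. It yields $|u(z_1)|\le U_0$.

\emph{Step 2: from the slab to the center.}
For $t_0\le t\le0$, let $U(t)$ be the maximum of $|u|$ on $\Omega\cap\{t'\le t\}$. This is a continuous function, and $U(t_0)\le U_0$ by Step 1.

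Suppose that $U(t)\le2U_0$. Let $z\in\Omega$ have time coordinate in $[t_0,t]$. As $\delta\le\rho$, the part of the backward cone of $z$ with $|y|\le\delta$ lies in $\Omega$. By \eqref{far}, \eqref{near} and \eqref{choice},
\begin{equation}\label{boot}
|u(z)|\le|u^D(z)|+\int_D|f_k(u)|\,d\nu_z\le1+\tfrac12+\tfrac12=2 .
\end{equation}
Thus $U(t)\le2U_0$ implies $U(t)\le U_0$. By continuity $U(0)\le U_0$, and then \eqref{boot} gives $|u(0,0)|\le2$. This closes the induction.
\end{proof}

\section{The singular set}\label{s:singular}

In this section $5<p<7$, and Theorem \ref{t:eps} is used with $\kappa=0$. We first express its hypotheses through the energy on a single time slice. Let $e_k$ be the energy density of $u_k$. Given $z_0=(t_0,x_0)$, put
\[
\cE_k(s)=s^{-\gamma}\int_{|x-x_0|\le s}e_k(t_0,x)\,dx .
\]

\begin{proposition}\label{p:crit}
There is $\epsilon_1>0$ such that, if $0<R\le t_0$ and
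\begin{equation}\label{crit}
R^a\|u_L\|_{L^\infty_{t,x}}+\sum_{j\ge0}2^{-ja}\cE_k(2^jR)^\theta\le\epsilon_1,
\end{equation}
then $|u_k(z)|\le4R^{-a}$ for $|z-z_0|\le R/2$.
\end{proposition}

\begin{proof}
Let $D$ be the upright diamond with center $z$ and radius $R/2$. By Lemma \ref{l:flux}(iii), $E(D)\le R^\gamma\cE_k(R)$. This is at most $\epsilon_0(R/2)^\gamma$ if $\epsilon_1$ is small.

For $z'\in\frac12D$, formula \eqref{kirch} gives
\[
u_k^D(z')=u_L(z')-\int_{\{t\ge0\}\setminus D}f_k(u_k)\,d\nu_{z'} .
\]
In this integral $|y|\ge R/8$. For $j\ge0$, the part of the cone where $2^{j-3}R\le|y|\le2^{j-2}R$ lies in the upright diamond with center $z_0$ and radius $2^{j+1}R$. By \eqref{far} and the identity $b=a+\gamma\theta$, it contributes $O\big((2^jR)^{-a}\cE_k(2^{j+1}R)^\theta\big)$. Hence $|u_k^D|\le C\epsilon_1R^{-a}$ on $\frac12D$. For small $\epsilon_1$, Theorem \ref{t:eps} gives $|u_k(z)|\le2(R/2)^{-a}\le4R^{-a}$.
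\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(i)]
Fix $t_0>0$. After passing to a subsequence of the sequence defining $u$, we may assume that $e_k(t_0,x)\,dx$ converges weakly to a measure $\mu$ of mass at most $E$. Choose $\epsilon_3>0$ with $\epsilon_3^\theta\sum_{j\ge0}2^{-ja}=\epsilon_1/2$.

Suppose that $\mu(\overline B(x_0,s))<\epsilon_3s^\gamma$ for all $0<s\le s_0$. Take $R=2^{-l}s_0\le t_0$, with $l$ so large that
\[
R^a\|u_L\|_{L^\infty_{t,x}}+\sum_{j>l}2^{-ja}(Es_0^{-\gamma})^\theta\le\epsilon_1/2 .
\]
For large $k$ in the subsequence we have $\cE_k(2^jR)\le\epsilon_3$ for $0\le j\le l$. So \eqref{crit} holds, and the $u_k$ are uniformly bounded on a fixed neighborhood of $(t_0,x_0)$. Thus $x_0\notin\cS_{t_0}$.

Consequently, every point of $\cS_{t_0}$ is the center of arbitrarily small balls with $\mu(\overline B(x,s))\ge\epsilon_3s^\gamma$. Vitali's covering lemma gives $\mathcal H^\gamma(\cS_{t_0})\lesssim E/\epsilon_3$.
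\end{proof}

\section{Large time behavior}\label{s:large}

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
Let $D$ be the upright diamond with center $(t,x)$ and radius $R=t/2$. Every upright diamond has energy at most $E$. So \eqref{kirch} and \eqref{far} give
\begin{equation}\label{inc}
|u_k^D|\le\frac{2K}t+CE^\theta t^{-a-\gamma\theta}\qquad\text{on }\tfrac12D .
\end{equation}
Suppose that $t\ge T_*$ and that the constant in the definition of $T_*$ is large. Then the right side of \eqref{inc} is at most $R^{-a}$, and $E(D)\le E\le\epsilon_0R^\gamma$. Theorem \ref{t:eps} with $\kappa=0$ yields
\begin{equation}\label{first}
\|u_k(t)\|_{L^\infty}\le4t^{-a},\qquad t\ge T_* .
\end{equation}

We now improve the exponent. From here on, constants may depend on the data, but not on $k$. Assume that $\|u_k(t)\|_{L^\infty}\lesssim t^{-\alpha}$ for $t\ge T_*$, with $\alpha>0$. For $t\ge2T_*$ and $\delta\le t/2$, the estimates \eqref{kirch}, \eqref{far} and \eqref{near} give
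\[
\|u_k(t)\|_{L^\infty}\lesssim t^{-1}+\delta^{-b}+\delta^2t^{-p\alpha}.
\]
Take $\delta=\min\{t/2,\ t^{p\alpha/(2+b)}\}$. Since $pb/(2+b)=(p-2)/3$, this replaces $\alpha$ by $\min\{b,\frac{p-2}3\alpha\}$. As $p>5$, finitely many iterations starting from \eqref{first} lead to $\alpha=b$. Passing to the limit in $k$ proves \eqref{decay}.

Finally,
\[
\|f(u(t))\|_{L^2}\lesssim\|u(t)\|_{L^\infty}^{(p-1)/2}E^{1/2},\qquad\|\nabla f(u(t))\|_{L^2}\lesssim\|u(t)\|_{L^\infty}^{p-1}E^{1/2}.
\]
Because $b>a=2/(p-1)$, it follows that $f(u)\in L^1([T_*,\infty);H^1)$. By uniqueness for the linear equation, $u$ is given on $[T_*,\infty)$ by Duhamel's formula. Hence
\[
u^+(t)=u(t)-\int_t^\infty\frac{\sin((t-t')|\nabla|)}{|\nabla|}f(u(t'))\,dt'
\]
is a free wave of finite energy, and \eqref{scatter} holds.
\end{proof}

If $u$ is a global classical solution, then $(u,u_t)(T_*)\in H^2\times H^1$, and $1<s_c<2$. So $u$ is bounded in the critical space and scatters there. This is the first alternative of Theorem \ref{t:classical}.

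\begin{proof}[Proof of Theorem \ref{t:large}]
For $\kappa=(p-7)/3$ we have $\gamma-a\kappa=\frac13>N\kappa$. We may therefore fix $\kappa>(p-7)/3$ with $\gamma-a\kappa>N\kappa$. Let $D$ be as in the preceding proof, let $M=C(1+t)^N$, and take $k$ so large that $u=u_k$ on $[0,2t]$.

For large $t$ we have $E\le\epsilon_0R^\gamma(R^aM)^{-\kappa}$, and the right side of \eqref{inc} is at most $R^{-a}$. Theorem \ref{t:eps} gives $\|u(t)\|_{L^\infty}\le4t^{-a}$ for large $t$. The argument that follows \eqref{first} used only $p>5$, so it applies unchanged.
\end{proof}

\section{Finite time blow-up solutions}\label{s:blowup}

\begin{proof}[Proof of Theorem \ref{t:classical}]
It remains to treat the case $T_+<\infty$. The classical solution $u$ is then unbounded as $t\to T_+$, and \eqref{first} forces $T_+\le T_*$.

Call $x_0$ a blow-up point if $u$ is unbounded in every neighborhood of $(T_+,x_0)$. Such a point exists, because the support of $u$ is bounded. All blow-up points belong to $\cS_{T_+}$ for any suitable solution. So they form a set of finite $\mathcal H^\gamma$ measure.

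We turn to \eqref{rate}. Fix a blow-up point $x_0$, and fix $R_0\le T_+/2$ with $R_0^a\|u_L\|_{L^\infty_{t,x}}\le\epsilon_1/2$. Let $T_+/2\le t<T_+$. For all large $k$, the quantity $\cE_k$ at $(t,x_0)$ does not depend on $k$; we call it $\cE$. We claim that
\begin{equation}\label{all}
\sum_{j\ge0}2^{-ja}\cE(2^jR)^\theta>\epsilon_1/2\qquad\text{whenever }4(T_+-t)\le R\le R_0 .
\end{equation}
Otherwise Proposition \ref{p:crit} would bound all $u_k$, for large $k$, on a fixed neighborhood of $(T_+,x_0)$. Then $u$ would be bounded there too, a contradiction.

Let $u_N$, $N\in2^{\mathbb Z}$, now denote the Littlewood--Paley pieces of $u$. Put
\begin{gather*}
c_N=N^{s_c}\|u_N(t)\|_{L^2}+N^{s_c-1}\|\partial_tu_N(t)\|_{L^2},\\
h(s)=\sum_N\min\{Ns,(Ns)^{-1}\}^{\frac\gamma{p+1}}c_N .
\end{gather*}
By Young's inequality for sequences,
\begin{equation}\label{square}
\sum_{s\in2^{\mathbb Z}}h(s)^2\lesssim\|(u(t),u_t(t))\|^2_{\dot H^{s_c}\times\dot H^{s_c-1}} .
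\end{equation}
On a ball $B$ of radius $s$, the inequalities of Bernstein and H\"older give
\begin{align*}
s^{-\frac\gamma2}\|\nabla_{t,x}u_N(t)\|_{L^2(B)}&\lesssim\min\big\{(Ns)^{\frac{3-\gamma}2},(Ns)^{-\frac\gamma2}\big\}\,c_N,\\
s^{-\frac\gamma{p+1}}\|u_N(t)\|_{L^{p+1}(B)}&\lesssim\min\big\{(Ns)^{\frac{3-\gamma}{p+1}},(Ns)^{-\frac\gamma{p+1}}\big\}\,c_N .
\end{align*}
Summing over $N$, we obtain $\cE(s)\lesssim h(s)^2+h(s)^{p+1}$.

For each $R$ in \eqref{all} there is $j\ge0$ with $\cE(2^jR)\gtrsim2^{ja/2}$. For this $j$ we have $h(2^jR)^2\gtrsim2^{ja/(p+1)}$. Thus
\[
\sum_{j\ge0}2^{-\frac{ja}{p+1}}h(2^jR)^2\gtrsim1 .
\]
Sum this over the dyadic $R$ between $4(T_+-t)$ and $R_0$, and use \eqref{square}. The result is
\[
\|(u(t),u_t(t))\|^2_{\dot H^{s_c}\times\dot H^{s_c-1}}\gtrsim\log_2\frac{R_0}{4(T_+-t)}-1,
\]
with an implicit constant independent of the data. This proves \eqref{rate}.
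\end{proof}

\appendix
\section{}

\subsection{Proof of Lemma \ref{l:F}}
Homogeneity gives $F(v)\sim|v|^{p+1}$, $v\cdot f(v)=(p+1)F(v)$ and $|v||f(v)|\lesssim F(v)$. We have $f_k=\phi'(F/k)f$ and $\phi(s)\le s$. So the bounds on $s\phi'/\phi$ give \eqref{F1}, together with $v\cdot f_k(v)\le(p+1)F_k(v)$. Since $|v|\gtrsim F_k(v)^{1/(p+1)}$, the estimate \eqref{F2} follows.

Along any ray, the derivative of $\log F_k$ with respect to $\log|v|$ lies in $[4,p+1]$. On any sphere centered at the origin, the values of $F_k$ are comparable, because $\phi(Cs)\le C\phi(s)$ for $C\ge1$. Hence, for each $C'$,
\[
\frac{F_k(v)}{|v|}\lesssim_{C'}\frac{F_k(w)}{|w|}\qquad\text{if }0<|v|\le C'|w| .
\]
This implies \eqref{F3}.

For \eqref{F4} we use $|w||f_k(v)|\lesssim|w|F_k(v)/|v|$. If $|v|\ge C'|w|$ with $C'$ large, then $|w||f_k(v)|\le F_k(v)$. Otherwise the last display gives $|w||f_k(v)|\lesssim F_k(w)$. \qed

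\subsection{The bound \eqref{kernel}}
Each entry of $\mathcal K$ is a finite sum of terms $\omega_{ij}(x)\,\mathcal R(t,x,\rho)$, where $\pi$ is a polynomial and
\begin{align*}
\mathcal R(t,x,\rho)&=\int\frac1\rho\,\psi_0\Big(\frac{t-\beta\cdot x}\rho\Big)\psi_1(\beta)\pi(\beta)\,d\beta\\
&=\iint\delta_0(t-s\rho-\beta\cdot x)\,\psi_0(s)\psi_1(\beta)\pi(\beta)\,ds\,d\beta .
\end{align*}
The last expression is the Radon transform of a fixed function in $C_c^\infty(\R^4)$, taken over a hyperplane with normal $(\rho,x)$. As a function of $(t,x,\rho)$, it is smooth for $(\rho,x)\ne0$ and homogeneous of degree $-1$. It vanishes unless $|t|\le C|(\rho,x)|=C\jb x$. Therefore $|\partial_{t,x}^{\,j}\mathcal R|\lesssim\jb x^{-1-j}$. Since $|\partial_x^{\,j}\nabla^2\omega|\lesssim\jb x^{\sigma-1-j}$, the bound \eqref{kernel} follows. \qed

\end{document}
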